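# Geodesic polygons in unitary groups: the multiplicative Horn problem in an arbitrary finite von Neumann algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the possible spectral distributions of unitaries $u_1,\dots,u_m$ with $u_1\cdots u_m=1$ in an arbitrary tracial von Neumann algebra. They are exactly those allowed by the inequalities of quantum Schubert calculus, with no Connes embeddability assumption. The same inequalities describe the operator-norm closure of every product of conjugacy classes in the unitary group of every II$_1$ factor. We deduce Thompson's exponential formula in all II$_1$ factors, and convexity of the rectifiable distance for all unitarily invariant norms.

## 1. Introduction

Andruchow and Larotonda [AL] proved that the rectifiable distance is locally convex in the unitary Fredholm group, and in the unitary group of a C\*-algebra with a faithful finite trace. Such theorems are inequalities between the sides of geodesic triangles. In a tracial von Neumann algebra, all the rectifiable $p$-distances between $u$ and $v$ are functions of one invariant, the spectral distribution of $u^*v$. The underlying question is therefore which distributions occur as the sides of a closed polygon:

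> Which probability measures $\mu_1,\dots,\mu_m$ on the circle are the distributions of unitaries with $u_1\cdots u_m=1$?

We answer this question completely.

### The matrix case

Fix $m\ge3$ and the points $z_j=j\in\mathbb C$, $1\le j\le m$. Let $1\le r<n$ and $d\ge0$, and let $I_j=\{I_j(1)<\dots<I_j(r)\}\subset\{1,\dots,n\}$. Call $(n,r,d;I_1,\dots,I_m)$ **admissible** if, for generic complete flags $F^1,\dots,F^m$ in $\mathbb C^n$, there is a holomorphic map $\varphi:\mathbb P^1\to\mathrm{Gr}(r,n)$ of degree $d$ with
$$\dim\big(\varphi(z_j)\cap F^j_{I_j(l)}\big)\ge l\qquad\text{for all }j,l.$$
This holds whenever the Gromov–Witten number counting these maps is nonzero.

**Theorem (Agnihotri–Woodward [AW], Belkale [Be]).** *Let $\alpha_1,\dots,\alpha_m\in\mathbb R^n$ be nonincreasing lists, each with sum $0$ and with $\alpha_j(1)-\alpha_j(n)\le1$. There are $U_j\in SU(n)$ with eigenvalues $e^{2\pi i\alpha_j(k)}$ and $U_1\cdots U_m=1$ if and only if*
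$$\sum_j\sum_{k\in I_j}\alpha_j(k)\le d$$
*for all admissible data with this $n$. The data with nonzero Gromov–Witten number suffice.*

By Klyachko's theorem [Kl], the inequalities with $d=0$ characterize in the same way the spectra of traceless Hermitian matrices with sum $0$.

### What was known in von Neumann algebras

Let $\mathcal R^\omega$ be an ultrapower of the hyperfinite II$_1$ factor $\mathcal R$. In algebras that embed in $\mathcal R^\omega$, spectral inequalities follow from the matrix case by approximation. Bercovici and Li [BL] solved the additive Horn problem in $\mathcal R^\omega$ in this way. Antezana, Larotonda and Varela [ALV, Theorem 4.4] obtained Thompson's exponential formula for embeddable factors.

Not every II$_1$ factor is embeddable [JNVWY]. Even the additive Horn problem detects this failure once matrix coefficients are allowed [CD].

The strongest result for arbitrary factors is that of Bercovici, Collins, Dykema, Li and Timotin [BCDLT]: the additive Horn inequalities always hold. It was applied to singular values of products in [BCDL]. These results concern classical Schubert calculus, the case $d=0$. The unitary problem needs higher degrees, and its inequalities are not all implied by the additive ones and the symmetries coming from the center of $SU(n)$ [OO]. To my knowledge, both the unitary problem and Thompson's formula were open for general II$_1$ factors.

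### New results

For self-adjoint $a$ in a tracial von Neumann algebra $(M,\tau)$, let $\lambda_a:[0,1)\to\mathbb R$ be the nonincreasing right-continuous function with the same distribution as $a$. For any such function put
$$\lambda^{(n)}(k)=n\int_{(k-1)/n}^{k/n}\lambda(t)\,dt,\qquad 1\le k\le n.$$
If $M$ is a II$_1$ factor, then $a=\int\lambda_a\,de_a$, where $e_a$ is a projection-valued measure on $[0,1)$ and $\tau\circ e_a$ is Lebesgue measure.

Every unitary $u$ in a II$_1$ factor has a **normalized logarithm**: a self-adjoint $a$ with $u=e^{2\pi ia}$, with $\tau(a)=0$, and with spectrum in an interval of length $1$. To get one, take the logarithm $a_0$ given by the branch $[0,1)$ and subtract the projection $e_{a_0}([0,\tau(a_0)))$.

The function $\lambda=\lambda_a$ depends only on the distribution $\mu$ of $u$. Indeed, extend it by $\lambda(t+1)=\lambda(t)-1$. The extension is nonincreasing and pushes Lebesgue measure to the periodic lift of $\mu$, which determines it up to translation. Translation by $s$ changes $\int_0^1\lambda$ by $-s$, so only one translate has mean zero. We call $\lambda$ the **angle function** of $\mu$.

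**Theorem A.** *Let $\mu_1,\dots,\mu_m$ be probability measures on the circle, with angle functions $\lambda_1,\dots,\lambda_m$. The following are equivalent.*

**(a)** *Some unital C\*-algebra with a tracial state contains unitaries $u_j$ with distributions $\mu_j$ and $u_1\cdots u_m=1$.*

**(b)** *For all admissible data,*
$$\sum_{j=1}^m\sum_{k\in I_j}\lambda_j^{(n)}(k)\le d.\tag{1}$$

**(c)** *For every $n$ there are $U_j\in SU(n)$ with eigenvalues $e^{2\pi i\lambda_j^{(n)}(k)}$ and $U_1\cdots U_m=1$.*

**(d)** *For every II$_1$ factor $M$ and all unitaries $u_j\in M$ with distributions $\mu_j$,*
$$\inf_{w_1,\dots,w_m\in U(M)}\|w_1u_1w_1^*\cdots w_mu_mw_m^*-1\|=0.$$

**(e)** *There are unitaries in $\mathcal R^\omega$ with distributions $\mu_j$ and product $1$.*

The main implication is (a)⇒(b). The implication (c)⇒(d) also needs an argument, because the approximation in (d) is in operator norm.

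**Theorem B (Thompson's formula).** *Let $x,y$ be self-adjoint elements of any II$_1$ factor $M$. There are unitaries $v_k,w_k\in M$ such that, in operator norm,*
$$e^{ix}e^{iy}=\lim_{k\to\infty}e^{i(v_kxv_k^*+w_kyw_k^*)}.$$

Section 7 gives three further consequences:

- The norm closure and the $L^2$ closure of a product of conjugacy classes coincide.
- The eigenvalue inequalities of [BCDLT] follow by scaling, and they have a converse in operator norm.
- The convexity theorem of [AL] for tracial algebras holds for every unitarily invariant norm.

### Method

For matrices, (1) holds because every parabolic bundle has a subbundle in the prescribed Schubert position. The existence of that subbundle rests on compactness, which is unavailable here. In [BCDLT] the required subspaces are constructed by explicit lattice formulas. We avoid constructing a subbundle of the given bundle at all.

We join the holomorphic structure defined by the $u_j$ to a generic finite-dimensional one by a complex line. We then count $L^2$ holomorphic spinors on a covering disc. At the first structure there are none, by subharmonicity. If (1) fails, the $L^2$ index theorem produces some at every structure near the second. This contradicts a rigidity property of operator pencils in a semifinite factor.

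The dictionary between unitary monodromy and parabolic bundles is that of Mehta and Seshadri [MS]. The idea of certifying semistability by the vanishing of twisted cohomology is due to Faltings [Fa]. Here the twist is by the regular representation of a surface group.

## 2. A lemma on pencils

Let $\mathcal N$ be a II$_\infty$ factor with trace $\mathrm{Tr}$. Let $\mathcal J$ be the norm-closed ideal generated by the projections of finite trace. We identify kernels with their projections.

**Lemma 1.** *Let $F\in\mathcal N$ be injective with $1-F^*F\in\mathcal J$, and let $K\in\mathcal J$. Then $F+tK$ is injective for all but countably many $t\in\mathbb C$.*

*Proof.* Otherwise there are $\delta,R>0$ and distinct nonzero $t_1,t_2,\dots$ with $|t_i|\le R$ and $\mathrm{Tr}\ker(F+t_iK)\ge2\delta$.

The projections $1_{[0,\eta]}(F^*F)$, $0<\eta<1$, have finite trace and decrease to $0$ as $\eta\to0$. Choose one of them, $e$, with $\mathrm{Tr}\,e<\delta$. There is $L\in\mathcal N$ with $LF=1-e$. Put
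$$A=LK\in\mathcal J,\qquad s_i=-1/t_i,\qquad p_i=\ker(A-s_i).$$
Then $p_i\ge\ker(F+t_iK)\wedge(1-e)$, so $\mathrm{Tr}\,p_i\ge\delta$.

Let $q_0=0$ and $q_i=p_1\vee\dots\vee p_i$. The operator $\prod_{l<i}(A-s_l)$ kills the range of $q_{i-1}$ and is a nonzero scalar on the range of $p_i$. Hence $p_i\wedge q_{i-1}=0$, and $q_i-q_{i-1}$ is equivalent to $p_i$. Choose projections $e_i\le q_i-q_{i-1}$ of trace $\delta$. They are mutually orthogonal. Since $A-s_i$ maps the range of $q_i$ into that of $q_{i-1}$, we have $e_iAe_i=s_ie_i$.

Write $A=A_0+A_1$ with $\mathrm{Tr}|A_0|<\infty$ and $\|A_1\|\le1/(2R)$. Then $|\mathrm{Tr}(e_iA_0)|\ge\delta/(2R)$ for every $i$. This contradicts $\sum_i|\mathrm{Tr}(e_iA_0)|\le\mathrm{Tr}|A_0|$. ∎

## 3. Square-integrable holomorphic spinors

Let $\Sigma=\Gamma\backslash\mathbb D$ be a compact Riemann surface of genus at least $2$, with its hyperbolic metric. Fix a square root $\kappa$ of its canonical bundle, and a II$_1$ factor $N$ acting on $L^2N$.

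Let $V$ be a holomorphic Hermitian vector bundle of finite rank on $\Sigma$. Let $B$ be a smooth $(0,1)$-form on $\Sigma$ with values in $\mathrm{End}(V)\otimes N$. Smoothness of operator-valued functions always refers to the norm topology.

Define $\mathcal K(V,B)$ to be the space of $L^2$ sections $f$, over $\mathbb D$, of the pullback of $V\otimes\kappa\otimes L^2N$ that satisfy $\bar\partial f+Bf=0$ as distributions.

**Proposition 2.**

1. *If $\deg V>0$, then $\mathcal K(V,B)\ne0$ for every $B$.*
2. *If $\mathcal K(V,B_0)=0$, then for every $B_1$ we have $\mathcal K(V,B_0+t(B_1-B_0))=0$ for all but countably many $t\in\mathbb C$.*

*Proof.* Let $D$ be the lift to $\mathbb D$ of the operator $\bar\partial$ on $V\otimes\kappa$. We use the following facts from Atiyah's theory of elliptic operators on coverings of compact manifolds [At].

- The minimal and maximal closed extensions of $D$ agree.
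- The spectral projections of $D^*D$ and $DD^*$ for bounded intervals have smooth kernels, and so have finite $\Gamma$-trace.
- The number $\dim_\Gamma\ker D-\dim_\Gamma\ker D^*$ equals the index on $\Sigma$.

By Riemann–Roch, that index is $\chi(V\otimes\kappa)=\deg V$.

Identify the source and target of $D$ by a $\Gamma$-equivariant unitary. The commutant of $\Gamma$ is isomorphic to $L\Gamma\bar\otimes B(\ell^2)$. Its tensor product $\mathcal N$ with $N$ is a II$_\infty$ factor, and multiplication by $B$ belongs to $\mathcal N$. Put
$$T=(1+D^*D)^{-1/2}\otimes1\in\mathcal J,\qquad F_B=(D\otimes1+B)T\in\mathcal N.$$
Since $T$ is a bijection onto the domain of $D\otimes1$, it maps $\ker F_B$ bijectively onto $\mathcal K(V,B)$.

For $B=0$, both $1-F_0^*F_0=T^2$ and $1-F_0F_0^*=(1+DD^*)^{-1}\otimes1$ lie in $\mathcal J$. So $F_0$ is invertible modulo $\mathcal J$, and its index $\mathrm{Tr}\ker F_0-\mathrm{Tr}\ker F_0^*$ is $\deg V$. By Breuer's theorem [Br], this index is unchanged by perturbations from $\mathcal J$. Since $F_B=F_0+BT$, part 1 follows.

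Part 2 is Lemma 1 with $F=F_{B_0}$ and $K=(B_1-B_0)T$. ∎

## 4. Rational curves with operator coefficients

Fix data $(n,r,d;I_1,\dots,I_m)$ and integers $d_1,\dots,d_r\ge0$ with sum $d$. Over a unital Banach algebra $N$, consider the system
$$\big(g_jP(z_j)h_j\big)_{kl}=\delta_{k,I_j(l)}\qquad\text{for all }j,l\text{ and all }k\ge I_j(l).\tag{2}$$
The parameters are $g_j\in GL_n(N)$. The unknowns are $h_j\in M_r(N)$ and an $n\times r$ matrix $P$ of polynomials over $N$ whose $l$-th column has degree at most $d_l$. In any solution, the rows of $g_jP(z_j)h_j$ indexed by $I_j$ form a triangular matrix with diagonal entries $1$. In particular $g_jP(z_j)h_j$ is left invertible.

Call the data **regular** if, for some $d_1,\dots,d_r$, there is a solution $(g^0,P^0,h^0)$ over $\mathbb C$ at which the derivative of the left side of (2) with respect to $(P,h)$ is surjective.

For $s\ge1$ put $I^{[s]}=\bigcup_{i\in I}\{(i-1)s+1,\dots,is\}$.

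**Lemma 3.**

1. *If $(n,r,d;(I_j))$ is admissible, there are regular data $(n,r,d;(I'_j))$ with $I'_j(l)\le I_j(l)$ for all $j,l$.*
2. *If $(n,r,d;(I_j))$ is regular, so is $(ns,rs,ds;(I_j^{[s]}))$.*
3. *For regular data and any $N$, the system (2) has a solution with invertible $h_j$ whenever $g\in GL_n(N)^m$ is close enough to $g^0$.*

*Proof.* (1) Let $F$ be the standard flag. For almost every $g\in GL_n(\mathbb C)^m$, admissibility gives a map $\varphi$ for the flags $g_j^{-1}F$. The corresponding subbundle of $\mathcal O^n$ splits as $\bigoplus_l\mathcal O(-d_l)$, with $d_l\ge0$ and $\sum d_l=d$. So it is the column span of a polynomial matrix $P$ as above. Column reduction of $g_jP(z_j)$ then solves (2) for some sets $I'_j$ with $I'_j(l)\le I_j(l)$.

There are only finitely many choices of $(d_l)$ and $(I'_j)$. For each choice, the left side of (2) is a submersion in $(g,P,h)$ at every solution. Indeed, $P(z_j)h_j$ has rank $r$, so varying $g_j$ varies $g_jP(z_j)h_j$ arbitrarily. Apply Sard's theorem to the projection from the solution manifold to the space of parameters $g$. It shows that, for almost every $g$, the derivative in $(P,h)$ is surjective at every solution. This proves the claim.

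(2) Regard the scalar solution as a solution over $N$. The derivative there is the scalar derivative tensored with $\mathrm{id}_N$, so it has a bounded right inverse. Now take $N=M_s(\mathbb C)$. The system for $(I_j^{[s]})$, with each $d_l$ repeated $s$ times, has the same unknowns and a subset of the scalar equations. Its derivative is therefore surjective.

(3) Use the same right inverse and the implicit function theorem in Banach spaces. The matrices $h_j^0$ are invertible, and so are the nearby $h_j$. ∎

## 5. The inequalities

Write $\lambda(t^-)$ for a left limit.

**Proposition 4.** *Let $M$ be a II$_1$ factor, and let $u_1,\dots,u_m\in M$ be unitaries with product $1$ and angle functions $\lambda_j$. For all regular data,*
$$\sum_j\sum_{k\in I_j}\lambda_j\big((k/n)^-\big)\le d.\tag{3}$$

*Proof.* Let $a_j$ be a normalized logarithm of $u_j$. Write $M=M_n(N)$ with $N$ a II$_1$ factor. The projections $e_{a_j}([\frac{k-1}n,\frac kn))$ have trace $1/n$. So there are unitaries $w_j\in M$ with
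$$w_j^*a_jw_j=\mathrm{diag}(a_{j1},\dots,a_{jn}),\qquad a_{jk}\ge\lambda_j((k/n)^-).$$
Fix an integer $q\ge4$ and put $b_{jk}=\lfloor q\lambda_j((k/n)^-)\rfloor$. Then
$$a_{jk}\ge b_{jk}/q,\qquad b_{j1}\ge\dots\ge b_{jn}\ge b_{j1}-q.\tag{4}$$

Let $\zeta:\Sigma\to\mathbb P^1$ be the compact Riemann surface of $y^q=\prod_j(z-z_j)$. There is a single point $p_j$ above $z_j$, with a local coordinate $y_j$ satisfying $y_j^q=z-z_j$. By Riemann–Hurwitz, $2\,\mathrm{genus}(\Sigma)-2\ge m(q-1)-2q>0$. Define two bundles on $\Sigma$:
$$E=\bigoplus_{k=1}^n\mathcal O\Big(\sum_jb_{jk}\,p_j\Big),\qquad S=\bigoplus_{l=1}^r\mathcal O\Big(\sum_jb_{j,I_j(l)}\,p_j-d_l\,\zeta^*(\infty)\Big).$$
We will prove that
$$\deg S=\sum_j\sum_{k\in I_j}b_{jk}-qd\le0.\tag{5}$$
Dividing by $q$ and letting $q\to\infty$ then gives (3).

Put $X=\mathbb C\setminus\{z_1,\dots,z_m\}$. Over $\zeta^{-1}(X)$, sections of $E$ and $S$ are simply column vectors of functions. A function $B\in C_c^\infty(X,M)$ defines the smooth form $\zeta^*(B\,d\bar z)$ with values in $\mathrm{End}(E)\otimes N$. We denote this form also by $B$, and do the same for $S$. On the plane, $\bar\partial$ means $\partial/\partial\bar z$.

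**Step 1. A frame with unitary monodromy.** Let $L_j$ be the ray going vertically down from $z_j$. Let $\log_j$ be the branch of $\log(z-z_j)$ with argument in $(-\pi/2,3\pi/2)$. Choose smooth real cutoffs $\chi_j$ with disjoint supports, with $\chi_j=1$ near $L_j$. Write $w_j=e^{ic_j}$ with $c_j$ self-adjoint. Off the rays, put
$$Y_0=\prod_j\exp(\chi_j\log_j\cdot a_j)\exp(i\chi_jc_j).$$
Near $L_j$ we have $Y_0=(z-z_j)^{a_j}w_j$. Its continuation across $L_j$ from left to right is $u_jY_0$.

Let $R=m+1$. On $|z|\ge R$, define $Z=u_1\cdots u_jY_0$ in the half-strip between $L_j$ and $L_{j+1}$, for $1\le j<m$, and $Z=Y_0$ elsewhere. Because $u_1\cdots u_m=1$, the function $Z$ extends smoothly across all the rays. Because $\tau(a_j)=0$, the form
$$\tau(Z^{-1}dZ)=i\sum_j\tau(c_j)\,d\chi_j$$
is exact.

By the theorem of Araki, Smith and Smith [ASS], the winding number $\frac1{2\pi i}\oint\tau(Z^{-1}dZ)$ is an isomorphism from $\pi_1(GL(M))=\pi_1(U(M))$ onto $\mathbb R$, for the norm topology. So $Z$ is null-homotopic. There is therefore a smooth $Z':\{|z|\ge R\}\to GL(M)$ equal to $Z$ for $|z|\le R+1$ and equal to $1$ for large $|z|$.

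Put $Y=Y_0$ for $|z|\le R$ and $Y=Y_0Z^{-1}Z'$ for $|z|\ge R$. The function $Y$ has these properties:

- It is smooth and invertible off the rays. It continues smoothly across them in $X$, up to a constant unitary factor on the left.
- Near $z_j$ it equals $w_j\,\mathrm{diag}\big((z-z_j)^{a_{jk}}\big)$.
- Near $\infty$ it is unitary and locally constant off the rays.

Hence $B_0=Y^{-1}\bar\partial Y$ belongs to $C_c^\infty(X,M)$.

**Step 2. We have $\mathcal K(E,B_0)=0$.** Let $\xi$ be the coordinate on $\mathbb D$. Let $\sigma$ be a holomorphic section of the pullback of $\kappa$ with $\sigma^2=d\xi$. Let $\Lambda\subset\mathbb D$ be the discrete set of points above $z_1,\dots,z_m,\infty$.

Take $f\otimes\sigma\in\mathcal K(E,B_0)$. Every local branch of $Yf$ is holomorphic on $\mathbb D\setminus\Lambda$, and the branches differ by unitaries. So $\phi=\|Yf\|^2$ is a well-defined subharmonic function on $\mathbb D\setminus\Lambda$. Near a point above $p_j$, (4) gives
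$$\phi=\sum_k\big\||z-z_j|^{a_{jk}}f_k\big\|^2\le\sum_k|y_j|^{2b_{jk}}\|f_k\|^2.$$
The right side is comparable to $|f|_E^2$. Away from the points $z_j$, the function $Y$ is bounded. By compactness of $\Sigma$, we get $\phi\le\mathrm{const}\cdot|f|_E^2$ everywhere.

Near $\Lambda$ we have $B_0=0$, so $f$ is a holomorphic section there and $\phi$ is locally bounded. Thus $\phi$ extends to a subharmonic function on $\mathbb D$.

Up to constants, $|\sigma|^2=1-|\xi|^2$ and the hyperbolic area form is $(1-|\xi|^2)^{-2}dA$. Therefore
$$\int_{\mathbb D}\frac{\phi(\xi)}{1-|\xi|^2}\,dA(\xi)<\infty.$$
The circular means of $\phi$ are nonnegative and nondecreasing in the radius, and the weight is not integrable. So $\phi=0$, and $f=0$.

**Step 3. Near a generic structure, $S$ maps into $E$.** Let $(g^0,P^0,h^0)$ be the regular solution of (2). Choose a smooth $G_1:\mathbb C\to GL_n(\mathbb C)$ equal to $g_j^0$ near $z_j$ and to $1$ near $\infty$. Put
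$$B_1=-(\bar\partial G_1)G_1^{-1},\qquad B_t=B_0+t(B_1-B_0),\qquad C=G_1^{-1}(B_1-B_0)G_1.$$
These all lie in $C_c^\infty(X,M)$. For $t$ near $1$, a Neumann series solves
$$W(z)=1+\frac{1-t}{\pi}\int_{\mathbb C}\frac{C(z')W(z')}{z-z'}\,dA(z')$$
in the bounded continuous $M$-valued functions, and $W\to1$ uniformly as $t\to1$. The solution satisfies $\bar\partial W=(1-t)CW$. So it is smooth, and it is holomorphic near the $z_j$ and at $\infty$. The function $G=G_1W$ satisfies
$$\bar\partial G+B_tG=0,$$
and $G(z_j)\to g_j^0$ as $t\to1$.

By Lemma 3(3), for all $t$ near $1$ there is a solution $(P,h)$ of (2) over $N$ with $g_j=G(z_j)$ and invertible $h_j$. Since $GL_r(N)$ is connected, there is a smooth $H:\mathbb C\to GL_r(N)$ equal to $h_j$ near $z_j$ and to $1$ near $\infty$. Put $\Psi=GPH$ and $B'=H^{-1}\bar\partial H$. Then
$$(\bar\partial+B_t)\,\Psi=\Psi\,(\bar\partial+B').\tag{6}$$

We check that $\Psi$ extends to a smooth section of $\mathrm{Hom}(S,E)\otimes N$ on all of $\Sigma$. Near $z_j$ it is holomorphic in $z$. In the local frames at $p_j$, its entries are
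$$y_j^{\,b_{jk}-b_{j,I_j(l)}}\,\Psi_{kl}.$$
If $k\le I_j(l)$, the exponent is nonnegative. If $k>I_j(l)$, the exponent is at least $-q$ by (4), and $\Psi_{kl}$ is divisible by $z-z_j=y_j^q$ by (2). Above $\infty$, the entries are $z^{-d_l}(GP)_{kl}$, which are holomorphic by the degree bounds on $P$.

So $\Psi$ is bounded, and (6) holds on all of $\Sigma$ by continuity. Hence $\Psi$ maps $\mathcal K(S,B')$ into $\mathcal K(E,B_t)$.

This map is injective. Indeed, the matrix $\Psi(z)$ is left invertible for $z$ near $z_1$. If $\Psi f=0$, then $f$ vanishes on an open set. But $Hf$ is holomorphic on the connected set $\mathbb D\setminus\Lambda$, so $f=0$.

**Step 4. Conclusion.** Suppose that $\deg S>0$. By Proposition 2(1) and Step 3, $\mathcal K(E,B_t)\ne0$ for all $t$ near $1$. By Proposition 2(2) and Step 2, this can happen for only countably many $t$. The contradiction proves (5). ∎

## 6. Realization in norm, and proof of Theorem A

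The averages $\lambda^{(n)}$ need not converge uniformly to $\lambda$, since $\lambda$ may have jumps. To get approximation in operator norm, we mix several values of $n$.

**Lemma 5.** *Let $a_1,\dots,a_m$ be self-adjoint elements of a II$_1$ factor $M$. For every $n$, let $A_j^{(n)}$ be a Hermitian $n\times n$ matrix with eigenvalues $\lambda_{a_j}^{(n)}$. Given $\varepsilon>0$, there are finitely many integers $n_\nu$, a unital embedding $\pi:\bigoplus_\nu M_{n_\nu}(\mathbb C)\to M$, and unitaries $w_j\in M$ such that*
$$\Big\|w_ja_jw_j^*-\pi\Big(\bigoplus_\nu A_j^{(n_\nu)}\Big)\Big\|<\varepsilon\qquad(1\le j\le m).$$

*Proof.* Fix $0<\delta<1/2$. Choose $0=t_0<\dots<t_s=1$ so that each $\lambda_{a_j}$ stays within $\delta$ of $c_{jl}=\lambda_{a_j}(t_{l-1})$ on $[t_{l-1},t_l)$.

We first write the vector $t=(t_0,\dots,t_s)$ as a convex combination
$$t=\sum_\nu\theta_\nu\frac{k_\nu}{n_\nu},\qquad\theta_\nu>0,\quad k_\nu\in\mathbb Z^{s+1},\quad\|k_\nu-n_\nu t\|_\infty<\delta.\tag{7}$$
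This device is familiar from birational geometry [BCHM, §3.7]. To prove (7), let $\Omega=\{k-nt:k\in\mathbb Z^{s+1},\,n\ge1\}$. Its closure is a group, because a closed subsemigroup of a torus is a group. So the convex hull of $\Omega\cap(-\delta,\delta)^{s+1}$ is nonempty, and its closure is symmetric about $0$. A convex set in finite dimensions contains the relative interior of its closure, so this hull contains $0$. Thus $\sum_\nu\beta_\nu(k_\nu-n_\nu t)=0$ with $\beta_\nu>0$. Taking $\theta_\nu$ proportional to $\beta_\nu n_\nu$ gives (7).

Since $\delta<1/2$, we have $0=k_{\nu,0}\le\dots\le k_{\nu,s}=n_\nu$. If $k_{\nu,l-1}<k\le k_{\nu,l}$, then all but a fraction $2\delta$ of the interval $[\frac{k-1}{n_\nu},\frac k{n_\nu})$ lies in $[t_{l-1},t_l)$. Hence
$$|\lambda_{a_j}^{(n_\nu)}(k)-c_{jl}|\le\delta+4\delta\|a_j\|.$$

Choose $\pi$ so that the unit of the $\nu$-th summand has trace $\theta_\nu$. In each summand, take the projection onto the eigenvectors of $A_j^{(n_\nu)}$ with indices $k_{\nu,l-1}<k\le k_{\nu,l}$. Let $f_{jl}$ be the image under $\pi$ of the direct sum of these projections. By (7), $\tau(f_{jl})=t_l-t_{l-1}$ exactly.

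So there is a unitary $w_j$ carrying $e_{a_j}([t_{l-1},t_l))$ to $f_{jl}$ for all $l$. Comparing both operators in the statement with $\sum_lc_{jl}f_{jl}$, we find that their distance is at most $2\delta+4\delta\|a_j\|$. Take $\delta$ small. ∎

**Proof of Theorem A.**

(a)⇒(b). Pass to the tracial von Neumann algebra generated by the $u_j$ in the GNS representation. Embed it in a II$_1$ factor, preserving the trace [BCDLT, §8]. By Lemma 3(1) and the monotonicity of the $\lambda_j$, it suffices to prove (1) for regular data. For such data, Lemma 3(2) and Proposition 4 give, for every $s$,
$$\frac1s\sum_j\sum_{k\in I_j^{[s]}}\lambda_j\Big(\big(\tfrac{k}{ns}\big)^-\Big)\le d.$$
As $s\to\infty$, these Riemann sums converge to the left side of (1).

(b)⇒(c). Apply the Agnihotri–Woodward–Belkale theorem to the lists $\lambda_j^{(n)}$.

(c)⇒(d). Let $a_j$ be normalized logarithms of the $u_j$. Write the matrices in (c) as $\exp(2\pi iA_j^{(n)})$, where $A_j^{(n)}$ has eigenvalues $\lambda_j^{(n)}$. The relation $\prod_j\exp(2\pi iA_j^{(n)})=1$ is preserved by direct sums and unital embeddings. Now apply Lemma 5.

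(d)⇒(e). Take $M=\mathcal R$ and pass to the ultrapower.

(e)⇒(a) is immediate. ∎

## 7. Consequences

### Products of conjugacy classes

**Corollary 6.** *Let $u_1,\dots,u_{m-1},v$ be unitaries in a II$_1$ factor $M$. Let $\mathcal C$ be the product of the conjugacy classes of $u_1,\dots,u_{m-1}$ in $U(M)$. The norm closure and the $L^2$ closure of $\mathcal C$ coincide. They contain $v$ if and only if the angle functions of $u_1,\dots,u_{m-1},v^*$ satisfy all the inequalities (1).*

*Proof.* If $v$ is in the $L^2$ closure, then (a) holds in $M^\omega$, so (b) holds. If (b) holds, then (d) and the conjugation invariance of $\mathcal C$ put $v$ in the norm closure. ∎

### The additive problem

**Corollary 7.** *Let $x_1,\dots,x_m$ be self-adjoint elements of trace zero in a II$_1$ factor $M$. The following are equivalent.*

1. *Some tracial von Neumann algebra contains self-adjoint $x_j'$ with $\lambda_{x'_j}=\lambda_{x_j}$ and $\sum_jx'_j=0$.*
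2. *The functions $\lambda_{x_j}$ satisfy all the inequalities (1) with $d=0$.*
3. *$\inf_{w_j\in U(M)}\|\sum_jw_jx_jw_j^*\|=0$.*

The implication 1⇒2 recovers the eigenvalue inequalities of [BCDLT].

*Proof.* Assume 1. For small $\varepsilon>0$, put $a_j=\varepsilon x_j'$ for $j<m$. Let $a_m$ be the small self-adjoint element with $\prod_je^{2\pi ia_j}=1$. The Baker–Campbell–Hausdorff formula gives $\tau(a_m)=0$ and $a_m=\varepsilon x'_m+O(\varepsilon^2)$ in norm. So the $a_j$ are normalized logarithms. Apply (1) with $d=0$, divide by $\varepsilon$, and let $\varepsilon\to0$. This gives 2.

Klyachko's theorem and Lemma 5 give 2⇒3. Passing to $M^\omega$ gives 3⇒1. ∎

### Proof of Theorem B

We use Thompson's theorem for matrices [Th], which rests on Horn's conjecture, proved in [Kl, KT]. It says that for Hermitian matrices $X,Y$ there are unitary conjugates $X',Y'$ with $e^{iX}e^{iY}=e^{i(X'+Y')}$.

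Apply Theorem A to $e^{ix}$, $e^{iy}$ and $(e^{ix}e^{iy})^*$. By (c), there are $U_n,V_n\in U(n)$ such that the spectral distributions of $U_n$, $V_n$ and $U_nV_n$ converge weakly to those of $e^{ix}$, $e^{iy}$ and $e^{ix}e^{iy}$.

Let $X_n$ be Hermitian with eigenvalues $\lambda_x^{(n)}$. The distributions of $e^{iX_n}$ and $U_n$ have the same limit. So their eigenvalues can be paired with mean square error tending to $0$. After conjugating $X_n$, we may assume that $\|e^{iX_n}-U_n\|_2\to0$ in the normalized Hilbert–Schmidt norm. Choose $Y_n$ in the same way for $y$ and $V_n$. Then the distribution of $e^{iX_n}e^{iY_n}$ converges to that of $e^{ix}e^{iy}$.

Apply the matrix theorem to $X_n,Y_n$, and pass to the tracial ultraproduct. We obtain self-adjoint $x',y'$, distributed as $x,y$, such that $e^{i(x'+y')}$ is distributed as $e^{ix}e^{iy}$.

Choose a self-adjoint $z\in M$ distributed as $x'+y'$. Apply Corollary 7 to $x,y,-z$ after subtracting their traces, which sum to $0$. It shows that $z$ is a norm limit of elements $vxv^*+wyw^*$ with $v,w\in U(M)$.

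Finally, $e^{iz}$ and $e^{ix}e^{iy}$ have the same distribution in the factor $M$. Matching their spectral projections on small arcs shows that $e^{ix}e^{iy}$ is a norm limit of conjugates of $e^{iz}$. The theorem follows. ∎

### The rectifiable distance

Let $\|\cdot\|_\Phi$ be any unitarily invariant norm on a II$_1$ factor $M$. Let $d_\Phi$ be the rectifiable distance it induces on $U(M)$, and let $d_\infty$ be the one induced by the operator norm.

**Corollary 8.** *For self-adjoint $x$ with $\|x\|\le\pi$, we have $d_\Phi(u,ue^{ix})=\|x\|_\Phi$. If $\beta(s)=ve^{isy}$ satisfies $d_\infty(u,\beta(s))\le\pi/2$ on an interval, then $s\mapsto d_\Phi(u,\beta(s))$ is convex on that interval.*

In [AL, §3], convexity is obtained for the operator norm and, on smaller balls, for the $p$-norms with $p\ge4$ even. For matrices and general norms it is due to Larotonda and Miglioli; see [La, Theorem 2.2].

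*Proof.* By the Russo–Dye theorem, $\|ab\|_\Phi\le\|a\|\,\|b\|_\Phi$. Put $\ell(u)=\big\||\arg u|\big\|_\Phi$, where $|\arg|:\mathbb T\to[0,\pi]$ is continuous. Then $\ell$ is norm continuous and conjugation invariant. Also $\ell(e^{ix})\le\|x\|_\Phi$, with equality if $\|x\|\le\pi$. So Theorem B gives
$$\ell(uv)\le\ell(u)+\ell(v).$$

Along a $C^1$ curve $\gamma$, we have $\ell(\gamma(t)^*\gamma(t+h))=h\|\dot\gamma(t)\|_\Phi+o(h)$ uniformly in $t$. Subdividing curves gives $d_\Phi(u,v)\ge\ell(u^*v)$, and one-parameter groups give equality. This proves the first assertion.

For the second, we may assume $u=1$. We have $\beta(s)^2=\beta(s+h)\cdot e^{-ihy}\beta(s)$, and the last factor is conjugate to $\beta(s-h)$. Since $|\arg\beta(s)|\le\pi/2$,
$$2\ell(\beta(s))=\ell(\beta(s)^2)\le\ell(\beta(s+h))+\ell(\beta(s-h)).$$
A continuous midpoint convex function is convex. ∎
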